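\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\def\C{{\mathbb C}}
\def\e{\varepsilon}
\def\o{\omega}
\def\p{\partial}
\def\pb{\bar\partial}
\def\K{{\cal K}}
\def\Tr{\operatorname{Tr}}
\def\Str{\operatorname{Str}}
\def\Vol{\operatorname{Vol}}
\def\dist{\operatorname{dist}}

\begin{document}

\title{Polyhedral Calabi--Yau manifolds, flat K\"ahler cones and determinants of Laplacians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} We extend to every complex dimension the Klochko--Kokotov formula for the determinant of the Laplacian on a polyhedral torus. For a polyhedral K\"ahler metric on a compact complex manifold with vanishing first Chern class, the BCOV combination of determinants equals that of the cohomologous Ricci-flat metric times a product over the vertices. Each factor is an explicit power of the value of the Ricci-flat volume form in distinguished coordinates, multiplied by a constant depending only on the tangent cone. The conical angles are arbitrary, and the singular hypersurface need not have normal crossings. We also show that the determinants of the Laplacians on $(p,q)$-forms exist on every compact complex manifold with a polyhedral K\"ahler metric, and we prove a comparison formula with no assumption on the Chern class.

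\section{Introduction}

An elliptic curve can be glued from plane triangles in many ways. By Troyanov's theorem \cite{Tro}, every real divisor $\sum\beta_kP_k$ of degree zero with $\beta_k>-1$ is the divisor of conical points of a flat conformal metric. The determinant of the Laplacian depends on this metric in a simple way. Klochko and Kokotov \cite{KK} proved that
\begin{equation}\label{KK}
\det\Delta=C\,\Im\sigma\,{\rm Area}\,|\eta(\sigma)|^4\prod_k|{\bf f}_k|^{-\beta_k/6}.
\end{equation}
Here $\sigma$ is the period of the curve, ${\bf f}_k$ is the value of the normalized holomorphic differential in the distinguished local parameter at $P_k$, and $C$ depends only on the angles. The factors in front of the product give the Ray--Singer determinant \cite{RS} of the smooth flat metric of the same area.

This result has been developed in several directions. Kokotov \cite{Kok} passed to arbitrary genus. Kalvin \cite{Kal} computed the constant and allowed nonzero curvature, and in \cite{Kal26} he treated surfaces with polygonal boundary. Korikov and Kokotov \cite{KorKok} found variational formulas with respect to the positions and angles of the conical points. All these papers concern complex dimension one.

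In higher dimensions the place of polyhedral surfaces is taken by the {\it polyhedral K\"ahler manifolds} of Panov \cite{Pan}, studied further by de Borbon and Panov \cite{dBP,dBP2}. They are glued from Euclidean simplices and have unitary holonomy. The metric is singular along a hypersurface, which is usually singular itself, so that strata of all depths appear. The place of $\det\Delta$ is taken by the torsion
$$T=\prod_{p,q}(\det\Delta_{p,q})^{(-1)^{p+q}pq}$$
of Bershadsky, Cecotti, Ooguri and Vafa \cite{BCOV}. For smooth K\"ahler metrics its variation is given by the anomaly formula of Bismut, Gillet and Soul\'e \cite{BGS}; see \cite{FLY} for the Calabi--Yau case. Ma \cite{Ma} extended the anomaly formula to orbifolds. Cheeger \cite{Ch80,Ch83} developed Hodge theory on piecewise flat spaces, and the anomaly of the real analytic torsion at an isolated conical point was studied in \cite{MV}. We know of no published formula for $T$ on polyhedral K\"ahler manifolds of dimension $n\ge2$ outside the orbifold case.

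Our main result, Theorem \ref{T1}, is formula (\ref{KK}) in arbitrary dimension. A vertex $P$ of an $n$-dimensional polyhedral K\"ahler manifold has $n$ orders $\beta_1,\dots,\beta_n$. If $c_1=0$, then
$$\frac{T(\mbox{polyhedral metric})}{T(\mbox{Ricci-flat metric})}=\prod_P{\cal C}(K_P)\,{\bf f}_P^{\,(-\beta_1)\cdots(-\beta_n)/6},$$
where ${\cal C}(K_P)$ depends only on the tangent cone at $P$. In particular, the singular strata of positive dimension contribute no factors. Theorem \ref{T2} removes the assumption $c_1=0$ at the price of one Bott--Chern term, and Theorem \ref{T3} treats each of the Ray--Singer torsions separately.

As in \cite{KK}, we smooth the metric at a small scale and apply the anomaly formula to the smooth metric. The analytic surgery of \cite{KK} rests on the conformal invariance of harmonic functions and is not available for $n\ge2$. We replace it by a smoothing which is local and commutes with dilations, together with a proof that the spectrum converges under this smoothing.

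\section{Flat conical metrics on complex manifolds}

\subsection{Polyhedral K\"ahler metrics}

Let $X$ be a compact connected complex manifold of dimension $n$. Consider a length metric which induces the topology of $X$ and makes it isometric to a finite complex of Euclidean simplices. Let $X^\circ$ be the set of points having a Euclidean neighbourhood, and put $Z=X\setminus X^\circ$. Following \cite{dBP}, we call the metric {\it polyhedral K\"ahler} if on $X^\circ$ it is a K\"ahler metric $g$. We denote the K\"ahler form by $\o$. For $n=1$ these are the flat conformal conical metrics. For $n=2$ all polyhedral K\"ahler manifolds in the sense of \cite{Pan} are of this form.

The balls $B(x,\rho)$ and the neighbourhoods $N(\rho)=\{\dist(\cdot,Z)<\rho\}$ always refer to the polyhedral metric. An {\it isomorphism} is a biholomorphic map preserving the lengths of curves. We use the following facts from \cite[\S1.3 and \S6]{dBP}.
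\begin{itemize}
\item The set $Z$ is a complex hypersurface or is empty.
\item A small ball centered at $x$ is isomorphic to a ball centered at the apex of the tangent cone $K_x$. The cone has global holomorphic coordinates $z:K_x\to\C^n$ in which the dilation with ratio $\lambda$ is
\begin{equation}\label{dil}
\delta_\lambda z=(\lambda^{a_1}z_1,\dots,\lambda^{a_n}z_n),\qquad a_j>0 .
\end{equation}
\item The maximal Euclidean factor of $K_x$ is invariant under the complex structure.
\end{itemize}
Below, a {\it cone} is the tangent cone of some polyhedral K\"ahler metric. A ball $B(x,\rho)$ is {\it conical} if it is isomorphic to the ball of radius $\rho$ about the apex of $K_x$, with $x$ corresponding to the apex.

The complex structure is parallel on the regular part. Hence translations along a simplex, or along a Euclidean factor, are holomorphic off the singular set, and by Riemann's extension theorem they are holomorphic everywhere. It follows that $X$ has finitely many tangent cones up to isomorphism. It also follows that every cone is isomorphic to a product $K=\C^k\times K'$, where $K'$ splits off no line. We write $k=k(K)$ and call $\Sigma(K)=\C^k\times\{0\}$ the {\it spine}. At a point $y\notin\Sigma(K)$ the radial direction splits off as well, so $k(K_y)>k(K)$. A point $P\in X$ is a {\it vertex} if $k(K_P)=0$. There are finitely many vertices.

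If $r$ is the distance to the apex of a cone, then $\o=\frac i2\p\pb r^2$ on its regular part. Two such local potentials differ by a continuous function which is pluriharmonic off $Z$, and hence pluriharmonic. Thus $\o$ is a closed positive current on $X$ and has a cohomology class $[\o]$.

\subsection{Distinguished local coordinates}

Let $P$ be a vertex. Define its {\it orders} $\beta_j>-1$ and its {\it curvature} $\kappa_P$ by
$$a_j=\frac1{1+\beta_j},\qquad \kappa_P=\prod_{j=1}^n(-\beta_j),$$
and put $|a|=a_1+\dots+a_n$. For a product of plane cones, the angles of the factors are $2\pi(1+\beta_j)$.

We call the coordinates (\ref{dil}) {\it distinguished} if their Lebesgue measure $d\mu$ gives mass one to the ball $\{r<1\}$. Given a smooth K\"ahler form $\o_0$ with volume form $dV_0$, define ${\bf f}_P>0$ by
\begin{equation}\label{f}
dV_0={\bf f}_P^2\,d\mu\ \mbox{ at } z=0,\qquad\mbox{or equivalently}\qquad
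{\bf f}_P^2=\lim_{\rho\to0}\rho^{-2|a|}\int_{B(P,\rho)}dV_0 .
\end{equation}
The second expression shows that ${\bf f}_P$ does not depend on the choice of coordinates.

\section{Polyhedral K\"ahler metrics and determinants of Laplacians}

\subsection{Determinants of Laplacians}

We rely on two results of Cheeger \cite{Ch80} on piecewise flat spaces (see also \cite{Ch83,You}). They take the following form because $X$ is a topological manifold, so that all links are homology spheres.
\begin{itemize}
\item[(C1)] The closure of the operator $d$, defined on smooth forms with compact support in $X^\circ$, is its maximal extension. That is, its domain consists of all $u\in L^2$ with $du\in L^2$ on $X^\circ$.
\item[(C2)] On a ball about the apex of a cone, the unreduced cohomology of the maximal $L^2$ de Rham complex consists of the constants.
\end{itemize}
Put $D=d+d^*$ and $\Delta=D^2$. On functions, $\Delta$ is the Friedrichs Laplacian.

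\begin{proposition}\label{P1}
The class $[\o]$ is a K\"ahler class. The operator $\Delta$ has discrete spectrum and preserves the bidegree. Its restriction $\Delta_{p,q}$ to $(p,q)$-forms has kernel of dimension $h^{p,q}(X)$. The function $\zeta_{p,q}(z)=\sum_{\lambda_j>0}\lambda_j^{-z}$, formed from the eigenvalues of $\Delta_{p,q}$, continues meromorphically to $\C$ and is regular at $0$.
\end{proposition}

This is proved in \S\ref{Ssm}--\S\ref{Sze}. We may therefore set, for polyhedral as well as for smooth K\"ahler metrics,
$$\det\Delta_{p,q}=e^{-\zeta_{p,q}'(0)},\qquad T_p=\prod_q(\det\Delta_{p,q})^{(-1)^qq},\qquad T=\prod_pT_p^{(-1)^pp}.$$
For $n=1$ one has $T=\det\Delta_{1,1}=\det\Delta_{0,0}$.

\begin{theorem}\label{T1}
Let $\o$ be a polyhedral K\"ahler metric on a compact complex manifold $X$ with $c_1(X)=0$ in $H^2(X,{\mathbb R})$. Let $\o_0\in[\o]$ be the Ricci-flat K\"ahler form given by Yau's theorem {\rm\cite{Yau}}. Then
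\begin{equation}\label{main}
T(\o)=T(\o_0)\prod_P{\cal C}(K_P)\,{\bf f}_P^{\,\kappa_P/6}.
\end{equation}
The product is taken over the vertices. The constant ${\cal C}(K)>0$, given by (\ref{const}) below, depends only on the isomorphism class of the cone $K$.
\end{theorem}

To state the general formula, consider a path $\o_s$, $0\le s\le1$, of smooth K\"ahler metrics. Let $\Theta_s$ be $i/2\pi$ times the curvature of $T^{1,0}X$, and let $\dot g_s=g_s^{-1}\p_sg_s\in{\rm End}\,T^{1,0}X$. Put
$$c_n'(\Theta;\dot g)=\p_b|_{b=0}\det(\Theta+b\dot g),\qquad
{\cal B}(\o_0,\o_1)=\int_0^1ds\int_Xc_1(\o_0)\wedge c_n'(\Theta_s;\dot g_s).$$
This is the pairing of the Ricci form of $\o_0$ with the Bott--Chern class of $c_n$, and it does not depend on the path.

\begin{theorem}\label{T2}
Let $\o$ be a polyhedral K\"ahler metric on any compact complex manifold, and let $\o_0\in[\o]$ be any smooth K\"ahler form. For the smoothing $\o_\e$ of \S\ref{Ssm}, the limit ${\cal B}(\o_0,\o)=\lim_{\e\to0}{\cal B}(\o_0,\o_\e)$ exists and is independent of the choices made there. With the same constants as in Theorem \ref{T1},
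\begin{equation}\label{main2}
T(\o)=T(\o_0)\,e^{-{\cal B}(\o_0,\o)/12}\prod_P{\cal C}(K_P)\,{\bf f}_P^{\,\kappa_P/6}.
\end{equation}
\end{theorem}

\begin{remark}{\rm
For $n=1$, formula (\ref{main}) reduces to (\ref{KK}); see \S\ref{Sone}. Formula (\ref{main2}) reduces to the flat case of the comparison formula of \cite{Kal}, where the constant is expressed through the Barnes double zeta-function.}
\end{remark}

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}

Throughout, $\e>0$ is small, and $C$, $c$ denote positive constants independent of $\e$.

\subsubsection{Smoothing of the metric}\label{Ssm}

A finite family $\K$ of cones is {\it closed} if it contains, up to isomorphism, all tangent cones of its members. The tangent cones of $X$ form such a family. Isomorphisms of balls are assumed to send center to center.

\begin{lemma}\label{L1}
{\rm(a)} For a closed family $\K$ there is $A\ge1$ with the following property. If $K\in\K$ and $\dist(x,\Sigma(K))\ge A\rho$, then $B(x,\rho)$ is isomorphic to a ball in a cone $K_y$ with $y\in K\setminus\Sigma(K)$.

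{\rm(b)} For every $M\ge1$ there is a finite set $J\subset[1,\infty)$ with the following property. For all $x\in X$ and all sufficiently small $\rho$, there are $y\in X$ and $\rho'\in J\rho$ such that $B(x,\rho)\subset B(y,\rho')$ and $B(y,M\rho')$ is conical. The same holds in a cone, for all $\rho$.
\end{lemma}

{\bf Proof.} (a) Translations and dilations bring $x$ into the compact set $\{0\}\times\{r=1\}\subset\C^k\times K'$. Cover this set by finitely many conical balls and take a Lebesgue number of the covering.

(b) Put $\rho_j=(A+M(A+1))^{n+1-j}\rho$. For small $\rho$ the ball $B(x,\rho_0)$ is isomorphic to a ball in a cone $K_0$, again by a Lebesgue number argument. Suppose that $B(x,\rho_j)$ has been identified with a ball in a cone $K_j$. If $\dist(x,\Sigma(K_j))\ge A\rho_{j+1}$, use (a) to identify $B(x,\rho_{j+1})$ with a ball in a cone $K_{j+1}$ with a larger spine. This process stops at some $j\le n$. Take for $y$ the point of $\Sigma(K_j)$ nearest to $x$, and put $\rho'=(A+1)\rho_{j+1}$. $\Box$

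\begin{lemma}\label{L2}
One can assign to every cone $K$ a bounded continuous function $\psi_K$, with $\psi_{\C^n}=0$, so that:
\begin{itemize}
\item[\rm(i)] $r^2+\psi_K$ is smooth and strictly plurisubharmonic;
\item[\rm(ii)] the assignment is compatible with all isomorphisms of cones, including translations along the spine;
\item[\rm(iii)] for each closed family $\K$ there is $R$ such that $\psi_K(x)=\psi_{K_1}(x_1)$ whenever $K,K_1\in\K$ and the balls $B(x,R)\subset K$ and $B(x_1,R)\subset K_1$ are isomorphic.
\end{itemize}
\end{lemma}

{\bf Proof.} We use descending induction on $k$. Suppose that the lemma holds for cones whose spines have dimension greater than $k$, and let $K=\C^k\times K'$ with $k(K)=k$. Let $R$ be the constant in (iii) for the family of cones $K_y$, $y\notin\Sigma(K)$.

For $x$ far from the spine, Lemma \ref{L1}(a) identifies $B(x,R+1)$ with a ball in one of these cones. Transplanting $\psi$ from that cone, we get a function $\psi'$ outside a tube around $\Sigma(K)$. By (iii) it is well defined, bounded and invariant under ${\rm Aut}\,K$. In particular it is a function on $K'$. Since local potentials differ by pluriharmonic functions, $\varphi=r^2+\psi'$ is smooth and strictly plurisubharmonic outside a compact subset of $K'$. It tends to $+\infty$ at infinity.

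Fix a large number $t_0$. Let $h$ be a smooth convex function which is constant for $t\le t_0$, has $h'>0$ for $t>t_0$, and equals $t$ for $t\ge t_0+2$. Then $h(\varphi)$, extended by a constant, is smooth and plurisubharmonic on $K'$, and strictly so where $\varphi>t_0$.

The group ${\rm Aut}\,K'$ fixes the apex and is compact. Averaging $|z|^2$ over it gives an invariant smooth strictly plurisubharmonic function $u$ on $K'$. Let $\chi$ be an invariant smooth cut-off function with compact support, equal to $1$ where $h(\varphi)\le t_0+2$. For small $\eta>0$ the function $h(\varphi)+\eta\chi u$ is strictly plurisubharmonic. We put
$$\psi_K=h(\varphi)+\eta\chi u-r^2\quad\mbox{on }K'$$
and pull this function back to $K$. Doing this for one cone in each isomorphism class, we obtain (i) and (ii).

It remains to check (iii) for a closed family $\K$ whose spines have dimension at least $k$. Let $\K'$ consist of the members with spine of dimension greater than $k$, and let $R'$ be its constant. By the construction and by (iii) for $\K'$, there is $b$ such that each $x\in K\in\K$ falls under one of two cases:
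\begin{itemize}
\item[(1)] $k(K)=k$ and $\dist(x,\Sigma(K))\le b$;
\item[(2)] $B(x,R')$ is isomorphic to a ball in a cone from $\K'$, and $\psi_K(x)$ is the value of $\psi$ at its center.
\end{itemize}
Take $R=\max(R',2b+1)$. If both $x$ and $x_1$ fall under (2), the claim follows from (iii) for $\K'$. Suppose that $x$ falls under (1), and let $y$ be the nearest point of the spine. Its image $y_1\in K_1$ has tangent cone $K$, so $y_1\in\Sigma(K_1)$ by the minimality of $k$. The isomorphism $B(y,b+1)\to B(y_1,b+1)$ commutes with dilations. Hence it extends to an isomorphism $K\to K_1$, and (ii) applies. $\Box$

\medskip
We fix such an assignment once and for all. On a cone put
$$\hat\o=\frac i2\p\pb(r^2+\psi_K),\qquad \o_{K,\e}=\e^2\delta_{1/\e}^*\hat\o .$$
By (iii), the functions $\e^2\psi_K\circ\delta_{1/\e}$ on the conical balls of $X$ glue to one function $\psi_\e$. We obtain a smooth family of smooth K\"ahler forms
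$$\o_\e=\o+\frac i2\p\pb\psi_\e\in[\o]$$
on $X$, with metrics $g_\e$. If $B(y,\rho)$ is conical, then $\o_\e=\o_{K_y,\e}$ on $B(y,\rho-R\e)$.

Fix $m$ and rescale by $1/\e$. By Lemma \ref{L1}(b), all balls $B(x,m\e)$, with the tensors $g$, $g_\e$ and $\e\p_\e g_\e$, then lie in finitely many fixed compact pieces of cones. This gives the first three of the following properties.
\begin{itemize}
\item[(S1)] One has $g_\e=g$ outside $N(C\e)$, and $\dot g_\e=g_\e^{-1}\e\p_\e g_\e$ is uniformly bounded.
\item[(S2)] The metrics $\e^{-2}g_\e$ have uniformly bounded geometry. The $g_\e$-volume of $N(C\e)$ tends to zero, so all the cohomologous metrics $g_\e$ have the same volume as $g$.
\item[(S3)] A curve leaving $B(x,\e)$ from its center has $g_\e$-length at least $c\e$. Consequently $\dist_{g_\e}(x,y)\ge c\,\dist(x,y)$ whenever $\dist(x,y)\ge\e$.
\item[(S4)] Let $\rho\ge\e$ be small, and let $x$ be at distance at least $C\rho$ from the vertices. Then $B(x,\rho)$ is isomorphic to a ball in a cone $\C\times K''$. On this ball the family $g_\e$ is the product of the fixed flat metric of $\C$ and a family of metrics on $K''$.
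\end{itemize}
Property (S4) follows from Lemma \ref{L1}(b), since the point $y$ given there is not a vertex, and from Lemma \ref{L2}(ii). Properties (S3) and (S4) also hold on a cone, with $\e=1$ and all $\rho\ge1$. In particular $\hat\o$ is complete.

\subsubsection{Comparison of the de Rham complexes}

Let each of $g'$, $g''$ be either $g$ or $g_\e$. We call an operator $L^2(g')\to L^2(g'')$ a {\it controlled chain map} if it preserves degrees, commutes with the closed operators $d$, has norm at most $C$, and enlarges supports by at most $C\e$. The next lemma is a quantitative form of Weil's proof of the de Rham theorem \cite{Weil}.

\begin{lemma}\label{L3}
{\rm(a)} There is a controlled chain map $\Phi:L^2(g')\to L^2(g'')$ with $\Phi1=1$ and of rank at most $C\e^{-2n}$.

{\rm(b)} If $Y:L^2(g')\to L^2(g')$ is a controlled chain map and $Y1=0$, then $Y=dH+Hd$ on the domain of $d$, with $\|H\|\le C\e$.
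\end{lemma}

{\bf Proof.} Rescale so that $\e=1$. This preserves the norms of operators of degree $0$, and accounts for the factor $\e$ in (b). Take a maximal $1$-separated set $\{x_i\}$ and put $U_i=B(x_i,3)$. The number of points $x_i$ in a ball of given radius is bounded. By (S3) there is a subordinate partition of unity $\chi_i$ which is uniformly Lipschitz in the target metric. For an ordered tuple $I=(i_0,\dots,i_m)$ put
$$U_I=U_{i_0}\cap\dots\cap U_{i_m},\qquad \xi_I=\chi_{i_0}\,d\chi_{i_1}\wedge\dots\wedge d\chi_{i_m}.$$
Only tuples with $U_I\ne\emptyset$ and $m\le2n+1$ are needed.

Every ball of fixed radius lies in an open set $V$ of bounded diameter on which the maximal complex for $g'$ has a contraction. By this we mean an operator $h$ with
\begin{equation}\label{contr}
dh+hd=1-\pi,\qquad\|h\|\le C,
\end{equation}
where $\pi$ is the orthogonal projection onto the constants. For $g'=g$, take a conical ball from Lemma \ref{L1}(b) and use (C2). For $g'=g_\e$, fix in each cone a Euclidean ball in the coordinates $z$ which contains $\{r\le1\}$. Dilate it by $\rho'$, and choose $M$ in Lemma \ref{L1}(b) so large that $g_\e$ is the model metric on the result. In both cases only finitely many Riemannian manifolds $V$ occur, so the bound is uniform.

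Choose such sets $V_I$, with contractions $h_I$, by induction on $m$. We require that $V_I$ contain $V_{I'}$ for every subtuple $I'$, and that $V_i$ contain a large neighbourhood of $U_i$.

We now construct uniformly bounded operators $s_I:L^2(V_I)\to L^2(U_I)$ preserving the domains of $d$. Brackets denote graded commutators, and
$$(\check ds)_I=\sum_l(-1)^ls_{I\setminus i_l}.$$
In case (a), let $s_iu$ be the constant $\pi_iu$, so that $[d,s_i]=0$. In case (b), let $s_i=Yh_i$. This is defined on $U_i$ because $Y$ is controlled, and $[d,s_i]=Y$ by (\ref{contr}) and $Y1=0$. For $m\ge1$ we solve
\begin{equation}\label{zig}
[d,s_I]=(-1)^{m+1}(\check ds)_I .
\end{equation}
By induction the operator $t=(\check ds)_I$ satisfies $[d,t]=0$. It annihilates the constants: either its degree is negative, or it is a difference $\pi_j-\pi_i$. Hence $t=t(dh_I+h_Id)=\pm[d,th_I]$, and $s_I=\pm th_I$ solves (\ref{zig}). For $m>2n$ this operator vanishes for reasons of degree.

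Put $S=\sum_I\xi_I\wedge s_I$. Since $\sum\chi_i=1$ and $\sum d\chi_i=0$, the sum of $\xi_I\wedge(\check ds)_I$ over tuples of length $m+1$ equals the sum of $d\xi_I\wedge s_I$ over tuples of length $m$. Together with (\ref{zig}) this gives
$$[d,S]=\sum_i\chi_i[d,s_i].$$
The operator $S$ is uniformly bounded, because the sets $V_I$ have bounded overlap. In case (b) take $H=S$. In case (a) take $\Phi=S$. Here each $s_I$ takes values in the constants, which gives the bound on the rank. $\Box$

\subsubsection{Convergence of the spectrum}

Let $D_\e$ and $\Delta^\e$ be the operators of the metric $g_\e$.

\begin{proposition}\label{P2}
{\rm(a)} The operator $\Delta$ has discrete spectrum and preserves the bidegree, and $\dim\ker\Delta_{p,q}=h^{p,q}(X)$. For all $p,q,j$, the $j$-th eigenvalue of $\Delta^\e_{p,q}$ tends to that of $\Delta_{p,q}$ as $\e\to0$.

{\rm(b)} Each of the operators $\Delta$, $\Delta^\e$ has at most $C(1+\lambda)^n$ eigenvalues in $[0,\lambda]$.

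{\rm(c)} There is $\nu>0$ such that for every $M$ and all smooth forms $u$, in the norms of $g_\e$,
$$\|u\|_{L^2(N(M\e))}\le C_M\,\e^\nu(\|u\|+\|D_\e u\|).$$
\end{proposition}

{\bf Proof.} {\it Step 1: counting eigenvalues.} The use of chain homotopies for this purpose follows \cite{GS}. Apply Lemma \ref{L3} with $g'=g''=g$ and $Y=1-\Phi$. For $u\in\ker\Phi$ in the domain of $D$,
$$\|u\|^2=(Hu,d^*u)+(Hdu,u)\le C\e\|u\|\,\|Du\|.$$
Since $\ker\Phi$ has codimension at most $C\e^{-2n}$, the spectrum of $\Delta$ is discrete and satisfies (b).

From now on let $\Phi:L^2(g_\e)\to L^2(g)$ and $\Psi:L^2(g)\to L^2(g_\e)$ be the maps of Lemma \ref{L3}(a). By Lemma \ref{L3}(b) they are mutually inverse up to homotopy. Hence
\begin{equation}\label{ker}
\dim\ker\Delta=\dim H^*(X,\C).
\end{equation}
Let $\Pi_\Lambda$ be the spectral projection of $\Delta$ for $[0,\Lambda]$, and put $E=d^*\Delta^{-1}(1-\Pi_\Lambda)$. Then $\|E\|\le\Lambda^{-1/2}$ and $1=\Pi_\Lambda+dE+Ed$. Combining this with $1-\Psi\Phi=dH+Hd$, we get
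$$1=\Psi\Pi_\Lambda\Phi+d(H+\Psi E\Phi)+(H+\Psi E\Phi)d .$$
Applying this identity to $u$ and taking the scalar product with $u$ gives
\begin{equation}\label{key}
\|u\|\le C\|\Pi_\Lambda\Phi u\|+C(\e+\Lambda^{-1/2})\|D_\e u\| .
\end{equation}
If $1\le\lambda\le c\e^{-2}$ and $\Lambda$ is a large multiple of $\lambda$, then $\Pi_\Lambda\Phi$ is therefore injective on the spectral subspace of $\Delta^\e$ for $[0,\lambda]$. This proves (b) for such $\lambda$. For $\lambda\ge c\e^{-2}$, (b) is the standard bound under bounded geometry (S2).

{\it Step 2: strong convergence.} Identify $L^2(g_\e)$ with $L^2(g)$ by the positive bundle map over $X^\circ$ which matches the pointwise Hermitian densities. It preserves the bidegree, and it is the identity where $g_\e=g$.

The quadratic forms $\|du\|^2_{g_\e}$ converge to $\|du\|_g^2$ in the sense of Mosco. Indeed, they agree with $\|du\|^2_g$, for small $\e$, on any given form with compact support in $X^\circ$, and such forms are a core by (C1). Conversely, if $u_\e\rightharpoonup u$ and $du_\e\rightharpoonup v$, testing against the same forms shows that $du=v$ for the maximal extension. The adjoint of (C1) gives the same convergence for $\|d^*u\|^2$.

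Mosco convergence implies strong resolvent convergence \cite{Mos}. Since
$$(1+\Delta)^{-1}=(1+d^*d)^{-1}+(1+dd^*)^{-1}-1,$$
the operators $G_\e=(1+\Delta^\e)^{-1}$ converge strongly to $G=(1+\Delta)^{-1}$. In particular $G$ preserves the bidegree.

{\it Step 3: norm convergence.} Let $\e_j\to0$, $u_j\rightharpoonup0$ and $\|D_{\e_j}u_j\|\le C$. We claim that $\|u_j\|\to0$.

By ellipticity and Rellich's theorem, $u_j\to0$ in $L^2_{\rm loc}(X^\circ)$. Choose cut-off functions $\eta_j\in C_0^\infty(X^\circ)$, $0\le\eta_j\le1$, exhausting $X^\circ$ so slowly that $\|\eta_ju_j\|+\|\,|d\eta_j|u_j\|\to0$. For $v_j=(1-\eta_j)u_j$ the norms $\|D_{\e_j}v_j\|$ are bounded. The forms $\Phi v_j$ are bounded and their supports shrink to $Z$, so $\Pi_\Lambda\Phi v_j\to0$. Now (\ref{key}) gives $\limsup\|v_j\|\le C\Lambda^{-1/2}$ for every $\Lambda$, which proves the claim.

If $w_j\rightharpoonup0$, then $G_{\e_j}w_j\rightharpoonup0$ by Step 2 and self-adjointness, so $\|G_{\e_j}w_j\|\to0$ by the claim. Also $\|Gw_j\|\to0$, since $G$ is compact. Together with Step 2 this yields $\|G_\e-G\|\to0$.

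Thus the eigenvalues converge in each bidegree, and $\dim\ker\Delta_{p,q}\ge h^{p,q}(X)$. Equality follows from (\ref{ker}). This proves (a).

{\it Step 4: proof of} (c). The operators $G_\e^{1/2}$ converge in norm to a compact operator. So for every $\eta>0$ there is $\theta>0$ such that, for all small $\e$,
$$\|u\|_{L^2(N(\theta))}\le\eta(\|u\|+\|D_\e u\|).$$
For each of the finitely many tangent cones, localize this inequality to a fixed conical ball in $X$, using a cut-off function provided by (S3). Then rescale. After decreasing $\theta$, we obtain for every conical ball $B(y,3\rho')$ with $\e\le\e_1\rho'$, where $\e_1=\e_1(\eta)$,
$$\|u\|_{L^2(N(\theta\rho')\cap B(y,\rho'))}\le C\eta\left(\|u\|_{L^2(B(y,2\rho'))}+\rho'\|D_\e u\|_{L^2(B(y,2\rho'))}\right).$$
Apply Lemma \ref{L1}(b), with $M=3$, to the balls of radius $\rho$ centered at a maximal $\rho/2$-separated subset of $Z$. The resulting balls $B(y,\rho')$ cover $N(\rho/2)$. The doubled balls have bounded overlap and lie in $N(C\rho)$. None of the constants $C$ depends on $\eta$.

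Sum the squares of the inequalities and fix $\eta$ small. We get $\vartheta\in(0,1/4)$ such that $m(\rho)=\|u\|_{L^2(N(\rho))}$ satisfies
$$m(\vartheta\rho)\le\tfrac12m(\rho)+\rho\|D_\e u\|\qquad\mbox{for } C\e\le\rho\le c .$$
Iteration gives (c) with $\nu=\log2/\log(1/\vartheta)$. $\Box$

\subsubsection{The zeta-functions}\label{Sze}

It is convenient to replace the heat operator by an operator with finite propagation, as in \cite{CGT}. Fix a real even Schwartz function $\phi$ with $\phi(0)=1$ whose Fourier transform has compact support. After a linear change of its argument we may assume that
$${\cal M}(z)=2\int_0^\infty s^{2z-1}\phi(s)\,ds=\frac1z+O(z)\qquad(z\to0).$$
Multiplication by Lipschitz functions preserves the domain of $D$, and this domain is defined by local conditions, by (C1). So the wave equation has finite propagation speed. Consequently the kernel of $\phi(sD)$ at $(x,x)$, $x\in X^\circ$, is determined by the ball $B(x,Cs)$. By (S3), the kernel of $\phi(sD_\e)$ at $(x,x)$ is determined by the metric $g_\e$ on $B(x,C(s+\e))$.

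Write $\Tr_{p,q}$ for the trace on $(p,q)$-forms, and $\Tr'_{p,q}$ for the trace with the zero modes omitted. The next lemma is a variant of Cheeger's heat trace expansion \cite{Ch83}.

\begin{lemma}\label{L4}
For small $s>0$, the trace $\Tr_{p,q}\phi(sD)$ is a polynomial in $1/s$.
\end{lemma}

{\bf Proof.} Consider a simplex of top dimension, with barycentric coordinates $t_0,\dots,t_{2n}$. These extend to Lipschitz functions on $X$. For a large constant $M$, divide the simplex into regions according to the nonempty set $I=\{i:t_i>Ms\}$.

In such a region, $B(x,Cs)$ lies in the open star of the face spanned by $I$. There the geometry is invariant under translations parallel to the face and homogeneous under dilations. So the trace density has the form $s^{-2n}e_I\big((t_j/s)_{j\notin I}\big)$, with $e_I$ integrable and independent of $s$.

For fixed $t_j=sx_j$, $j\notin I$, the slice of the region has volume proportional to
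$$\Big(1-s\sum_{j\notin I} x_j-|I|Ms\Big)^{|I|-1}.$$
Integrating over $x\in[0,M]^{2n+1-|I|}$, we get $s^{1-|I|}$ times a polynomial in $s$ of degree at most $|I|-1$. $\Box$

\medskip
For $\Re z>n$ one has
$$\zeta_{p,q}(z){\cal M}(z)=2\int_0^\infty s^{2z-1}\Tr'_{p,q}\phi(sD)\,ds .$$
By Lemma \ref{L4} the right side is meromorphic, with at most a simple pole at $0$. This completes the proof of Proposition \ref{P1}. Comparing the constant terms at $z=0$, we also find
\begin{equation}\label{fp}
\log T_p(\o)=\mathop{\rm f.p.}_{\tau\to0}L_p(\o,\tau),\qquad
L_p(\o,\tau)=-2\int_\tau^\infty\sum_q(-1)^qq\,\Tr'_{p,q}\phi(sD)\,\frac{ds}s .
\end{equation}
The finite part is obtained by discarding the negative powers of $\tau$ and the multiple of $\log\tau$. Formula (\ref{fp}) holds for smooth metrics too, since the trace then has an asymptotic expansion in powers of $s$.

\subsubsection{Localization at the vertices}

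\begin{theorem}\label{T3}
For each $p$ and each cone $K$ with $k(K)=0$ there are numbers $\ell_p(K)$ and $\gamma_p(K)$, given by (\ref{gam}), with the following property. For every polyhedral K\"ahler metric on a compact complex manifold and all sufficiently small $\e$,
\begin{equation}\label{loc}
\log T_p(\o)=\log T_p(\o_\e)-\sum_P\big(\ell_p(K_P)\log\e+\gamma_p(K_P)\big).
\end{equation}
\end{theorem}

{\bf Proof.} Fix $p$ and write $\Str=\sum_q(-1)^q\Tr_{p,q}$. Let $Q$ be multiplication by $q$ on $(p,q)$-forms. Define the bundle endomorphism $\alpha_\e$ by $\e\p_\e(u,v)_\e=(\alpha_\e u,v)_\e$. By (S1) it is uniformly bounded and supported in $N(C\e)$.

We begin with the usual computation \cite{RS,BGS}. From $\Delta^\e=2[\pb,\pb^*]$, $\e\p_\e\pb^*=[\pb^*,\alpha_\e]$ and $[Q,\pb]=\pb$ one obtains
$$\e\p_\e\Str\big(Q\phi(sD_\e)\big)=\frac s2\,\p_s\Str\big(\alpha_\e\phi(sD_\e)\big).$$
As $s\to\infty$, the supertrace on the right tends to the supertrace of $\alpha_\e$ on the harmonic forms. This limit is the logarithmic derivative of the $L^2$ metric on the determinant of $H^*(X,\Omega^p)$. It vanishes, because by the Hodge--Riemann relations the $L^2$ metric depends only on the K\"ahler class. Hence
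\begin{equation}\label{var}
\e\p_\e L_p(\o_\e,\tau)=\Str\big(\alpha_\e\phi(\tau D_\e)\big).
\end{equation}

The density of this supertrace vanishes at all points whose distance from the vertices exceeds $C(\tau+\e)$. Indeed, by (S4) and finite propagation it may be computed there on a cone $\C\times K''$. Let $w$ be the coordinate on $\C$. Multiplication by $d\bar w$ commutes with the Laplacian and with $\alpha_\e$. It pairs the components not containing $d\bar w$ with those containing it, and changes the parity of $q$.

For the same reason, on a cone $K$ with $k(K)=0$ the integrand in
$$F_{p,K}(u)=\int_K\sum_q(-1)^q{\rm tr}_{p,q}\big[\hat\alpha\,\phi(u\hat D)\big](x,x)\,d\hat V$$
is supported in $\{r\le C(1+u)\}$. The hats refer to the family $\o_{K,\e}$ at $\e=1$. By locality and scaling, there is $\tau_0>0$ such that for $\tau,\e\le\tau_0$ the part of (\ref{var}) near $P$ is exactly $F_{p,K_P}(\tau/\e)$. Thus
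\begin{equation}\label{var2}
\e\p_\e L_p(\o_\e,\tau)=\sum_PF_{p,K_P}(\tau/\e).
\end{equation}

Let $u_j$ be orthonormal eigenforms of $\Delta^\e$, with eigenvalues $\lambda_j$. Proposition \ref{P2}(b),(c) gives, for each vertex,
$$|F_{p,K_P}(\tau_0/\e)|\le C\sum_j|\phi(\tau_0\sqrt{\lambda_j})|\,\|u_j\|^2_{L^2(N(C\e))}\le C\e^{2\nu}.$$
So $F_{p,K}(u)=O(u^{-2\nu})$ as $u\to\infty$. As $u\to0$, the function $F_{p,K}$ is the integral over a fixed compact set of a trace density of a smooth metric. It therefore has an asymptotic expansion in the powers $u^{2j-2n}$, $j\ge0$. We can thus define $\ell_p$ and $\gamma_p$ by
\begin{equation}\label{gam}
\int_t^\infty F_{p,K}(u)\frac{du}u=\sum_{j=1}^nb_jt^{-2j}-\ell_p(K)\log t+\gamma_p(K)+o(1),\qquad t\to0 .
\end{equation}

For fixed $\tau$, Proposition \ref{P2}(a),(b) shows that $L_p(\o_\e,\tau)\to L_p(\o,\tau)$ as $\e\to0$. Here it matters that the dimensions of the kernels agree, so that no positive eigenvalue tends to zero. Integrating (\ref{var2}) from $0$ to $\e$, we get
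$$L_p(\o_\e,\tau)-L_p(\o,\tau)=\sum_P\int_{\tau/\e}^\infty F_{p,K_P}(u)\frac{du}u .$$
The finite part of this identity as $\tau\to0$ is (\ref{loc}). $\Box$

\subsubsection{The Bismut--Gillet--Soul\'e formula}

For a path of smooth K\"ahler metrics in one cohomology class, the anomaly formula \cite[Theorem 1.23]{BGS} reads
$$\p_s\log T_p(\o_s)=\int_X\p_b|_{b=0}\big[{\rm Td}\cdot{\rm ch}\,\Omega^p\big]_{n+1}(\Theta_s+b\dot g_s).$$
The subscript denotes the homogeneous part of degree $n+1$ of the invariant power series. Together with (\ref{loc}), this compares $T_p(\o)$ with $T_p(\o_0)$ for every $p$.

For the torsion $T$ we use the identity of \cite{BCOV}, written in Chern roots:
$${\rm Td}\sum_p(-1)^pp\;{\rm ch}\,\Omega^p=-c_n\sum_j\frac1{e^{x_j}-1}=-c_{n-1}+\frac n2c_n-\frac1{12}c_1c_n+\dots$$
It gives
$$\p_s\log T(\o_s)=-\frac1{12}\int_X\big({\rm tr}\,\dot g_s\;c_n(\o_s)+c_1(\o_s)\wedge c_n'(\Theta_s;\dot g_s)\big).$$
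Recall that $\p_sc_n(\o_s)=\frac i{2\pi}\pb\p\,c_n'(\Theta_s;\dot g_s)$ and $c_1(\o_s)-c_1(\o_0)=\frac i{2\pi}\pb\p\log(dV_s/dV_0)$. Integration in $s$ then yields
\begin{equation}\label{BGS}
\log\frac{T(\o_1)}{T(\o_0)}=-\frac1{12}\int_X\log\frac{dV_1}{dV_0}\;c_n(\o_1)-\frac1{12}{\cal B}(\o_0,\o_1).
\end{equation}
For $n=1$ this is Polyakov's formula. The Calabi--Yau case is the one used in \cite{FLY}.

\subsubsection{The curvature of a vertex}

\begin{lemma}\label{L5}
On the tangent cone $K$ at a vertex $P$, the form $c_n(\hat\o)$ has compact support and $\int_Kc_n(\hat\o)=\kappa_P$.
\end{lemma}

{\bf Proof.} Let $e=\sum a_jz_j\p_{z_j}$ be the Euler field, and let $L=\hat\nabla e\in{\rm End}\,T^{1,0}K$. Consider the inhomogeneous form
$$\Xi=\det(L-1+\hat\Theta),$$
whose part of top degree is $c_n(\hat\o)$.

Far from the apex, (S4) provides a local holomorphic function $w$ such that $dw$ is parallel for both $g$ and $\hat g$. For the flat metric $\nabla e={\rm Id}$, so $d(ew)=dw$ on the regular part, and by continuity everywhere. Hence $dw\circ L=dw$ and $dw\circ\hat\Theta=0$. The matrix $L-1+\hat\Theta$ thus has a zero row, and $\Xi$ has compact support.

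We apply Bott's residue formula \cite{Bott}. For an invariant polynomial $f$ and a holomorphic vector field with nondegenerate zeros, it states that $\int f(L+\hat\Theta)$ is the sum of $f(L)/\det L$ over the zeros. Its proof uses Stokes' theorem away from the zeros, and so it applies on an open manifold when the integrand has compact support. The only zero of $e$ is the apex, where $L$ has eigenvalues $a_j$. Therefore
$$\int_K\Xi=\prod_j(1-a_j^{-1})=\kappa_P.\qquad\Box$$

By (S4), the form $c_n(\o_\e)$ is supported in the balls $B(P,C\e)$. So the lemma implies
\begin{equation}\label{GB}
\sum_P\kappa_P=\chi(X).
\end{equation}
For $n=2$, compare the formula for the second Chern class in \cite{Pan}.

\subsubsection{End of the proof}

By (S4), the form $c_n'(\Theta_\e;\dot g_\e)$ also vanishes outside the balls $B(P,C\e)$, since the matrix $\Theta_\e+b\dot g_\e$ has a zero row there. Its pull-back by $\delta_\e$ is a fixed compactly supported form on $K_P$. On the support of this form, $\delta_\e^*c_1(\o_0)=O(\e^{2\min a_j})$. Hence
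$$\e\p_\e{\cal B}(\o_0,\o_\e)=O(\e^c),$$
and the limit ${\cal B}(\o_0,\o)$ exists.

Two assignments satisfying Lemma \ref{L2} are joined by a segment of such assignments. By the same argument the derivative of ${\cal B}$ along this segment is $O(\e^c)$. So the limit does not depend on the assignment.

Now take $\o_1=\o_\e$ in (\ref{BGS}), and pull the first integral back by $\delta_\e$ near each vertex. By (\ref{f}), uniformly on compact sets,
$$\delta_\e^*dV_\e=\e^{2n}d\hat V,\qquad\delta_\e^*dV_0=\e^{2|a|}({\bf f}_P^2+o(1))\,d\mu .$$
By Lemma \ref{L5}, the contribution of $P$ to the first term of (\ref{BGS}) is
$$\frac{\kappa_P}6\log{\bf f}_P+\frac{\kappa_P}6(|a|-n)\log\e+\frac1{12}\int_{K_P}\log\frac{d\mu}{d\hat V}\;c_n(\hat\o)+o(1).$$
Define
\begin{equation}\label{const}
\log{\cal C}(K)=\frac1{12}\int_K\log\frac{d\mu}{d\hat V}\;c_n(\hat\o)-\sum_p(-1)^pp\,\gamma_p(K).
\end{equation}
This number involves only the cone $K$ and the choices of $\psi_K$ and $\phi$, which were made once and for all. Combining (\ref{BGS}) with Theorem \ref{T3}, we obtain
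$$\log\frac{T(\o)}{T(\o_0)}=\sum_P\Big(\log{\cal C}(K_P)+\frac{\kappa_P}6\log{\bf f}_P\Big)-\frac1{12}{\cal B}(\o_0,\o)+b\log\e+o(1)$$
with some number $b$. The left side does not depend on $\e$. Hence $b=0$, and (\ref{main2}) follows.

If $\o_0$ is Ricci-flat, the form $c_1(\o_0)$ vanishes identically. Then ${\cal B}(\o_0,\o)=0$, and we get (\ref{main}). $\Box$

\section{Manifolds with a holomorphic volume form}

Suppose that $X$ carries a nowhere vanishing holomorphic $n$-form $v$. At a vertex write $v=v_P\,dz_1\wedge\dots\wedge dz_n$ in distinguished coordinates. Let $|v|^2$ be the measure which in local coordinates is Lebesgue measure times the squared modulus of the coefficient of $v$, and put $\|v\|^2=\int_X|v|^2$.

The Ricci-flat volume form is $dV_0=\Vol(X,\o)\,|v|^2/\|v\|^2$. By (\ref{GB}), formula (\ref{main}) becomes
\begin{equation}\label{vol}
T(\o)=T(\o_0)\left(\frac{\Vol(X,\o)}{\|v\|^2}\right)^{\chi(X)/12}\prod_P{\cal C}(K_P)\,|v_P|^{\kappa_P/6}.
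\end{equation}

\subsection{Elliptic curves}\label{Sone}

For $n=1$ one has $\kappa_P=-\beta$ and $\chi(X)=0$. Our distinguished coordinate differs from the distinguished local parameter of \cite{KK} by a factor depending only on $\beta$. By \cite{RS},
$$T(\o_0)={\rm const}\cdot{\rm Area}\cdot\Im\sigma\,|\eta(\sigma)|^4 .$$
So (\ref{vol}) is exactly (\ref{KK}).

\subsection{Complex tori and K3 surfaces}

In the next two cases the factor $T(\o_0)$ disappears, and no spectral data of a smooth metric on $X$ remain in the formula.

\begin{corollary}
For a polyhedral K\"ahler metric on a complex torus of dimension $n\ge2$,
$$T(\o)=\prod_P{\cal C}(K_P)\,|v_P|^{\kappa_P/6}.$$
\end{corollary}

{\bf Proof.} For the flat metric, $\Delta_{p,q}$ is the sum of $\binom np\binom nq$ copies of $\Delta_{0,0}$. Since $\sum_q(-1)^qq\binom nq=0$ for $n\ge2$, we have $T(\o_0)=1$. $\Box$

\begin{corollary}
For a polyhedral K\"ahler metric on a K3 surface,
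$$\frac{\det\Delta_{0,0}}{\det\Delta_{0,2}}=\frac{\Vol(X,\o)}{\|v\|^2}\prod_P{\cal C}(K_P)^{1/2}\,|v_P|^{\beta_1(P)\beta_2(P)/12}.$$
\end{corollary}

{\bf Proof.} Let $S_{pq}$ be the nonzero spectrum of $\Delta_{p,q}$, with multiplicities. On a smooth K\"ahler surface,
$$S_{01}=S_{12}=S_{21}=S_{00}+S_{02},\qquad S_{11}=2S_{01},\qquad S_{22}=S_{00}.$$
By Proposition \ref{P2}(a) these relations also hold for $\o$. Hence $T=(\det\Delta_{0,0}/\det\Delta_{0,2})^2$ for both $\o$ and $\o_0$. For the Ricci-flat metric, multiplication by the parallel form $\bar v$ identifies $\Delta_{0,0}$ with $\Delta_{0,2}$, so $T(\o_0)=1$. It remains to use (\ref{vol}) with $\chi(X)=24$. $\Box$

\begin{remark}{\rm
Polyhedral metrics on K3 surfaces are constructed in \cite[\S2]{Pan}. The method of branched coverings used there gives examples in all dimensions. The Fermat hypersurface of degree $n+2$ in $\C P^{n+1}$ has trivial canonical bundle, and it covers $\C P^n$ with branching along $n+2$ hyperplanes in general position. Any polyhedral K\"ahler metric on $\C P^n$ for which these hyperplanes are subcomplexes therefore lifts to it.

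For instance, take the $n$-th symmetric power of an arbitrary polyhedral sphere (Gromov's example, see \cite{Pan}), with the hyperplanes of divisors passing through $n+2$ given points. Moving the other conical points of the sphere produces families of arbitrarily large dimension in which the tangent cones are constant. In such a family the product of the constants in (\ref{vol}) does not change. Polyhedral metrics on $\C P^n$ which are singular along hyperplane arrangements are studied in \cite{Pan,dBP2}.}
\end{remark}

\section{Summary and outlook}

The determinants of the Laplacians on $(p,q)$-forms exist for every polyhedral K\"ahler metric on a compact complex manifold, and their BCOV combination obeys the comparison formula (\ref{main2}). When $c_1=0$, this formula is a product over the vertices, of which (\ref{KK}) is the one-dimensional case.

Two questions remain open. First, for $n\ge2$ we have expressed ${\cal C}(K)$ through integrals on the smoothed cone, but we have not evaluated it in terms of special functions, as was done for $n=1$ in \cite{Kal}. Second, we have assumed that the underlying complex space is nonsingular. For a singular space one would like to compare the polyhedral torsion with the torsion of a resolution. Lemma \ref{L3} no longer applies in that setting, because the exceptional fibres carry cohomology.

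\end{document}
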